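\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\D}{\mathbf D}
\newcommand{\HH}{\mathbf H}
\newcommand{\CC}{\mathscr C}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Minimal surfaces on nonsmooth supports]{Free boundary minimal surfaces on $\CC^1$, Lipschitz and convex supports}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A10; Secondary 49Q05, 30H10}
\keywords{Minimal surfaces, free boundary, nonsmooth supports, Hardy spaces}

\begin{abstract}
We treat the free boundary problem for minimal discs without any bound on the curvature of the support. A minimal surface whose rectifiable boundary meets a $\CC^1$ submanifold orthogonally is H\"older continuous with every exponent less than $1$. On a Lipschitz hypersurface of slope $\tan\theta$ we obtain an estimate with the sharp exponent $1-2\theta/\pi$, and the free traces of minimizers are rectifiable. We deduce that every compact $\CC^1$ submanifold and every convex body in $\R^n$ supports a stationary minimal disc, and that every convex body in $\R^3$ contains an embedded one. This extends theorems of Struwe, Fraser and Gr\"uter--Jost.
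\end{abstract}

\maketitle

\section{Introduction}

Let $\D$ be the unit disc, $\mathbf T$ its boundary and $\HH$ the upper half-plane. Put $B_r=\{|z|<r\}$, $B_r^+=B_r\cap\HH$ and $I_r=(-r,r)$; the index is omitted when $r=1$. If $X:B^+\to\R^n$ is harmonic, then
$$F=X_x-iX_y$$
is holomorphic. The energy of $X$ is $E(X)=\int|F|^2\,dx\,dy$. We call $X$ a \emph{minimal surface} if $F\cdot F:=\sum F_j^2=0$. Its area is then $E(X)/2$.

We write $F\in H^p_\loc$ if every point of $I$ is the centre of a half-disc in which $|F|^p$ has a harmonic majorant. Suppose that a minimal surface $X$ is continuous on $B^+\cup I$ and that its trace $X|_I$ is locally rectifiable. Then $X_x$ is locally the Poisson integral of a measure plus a smooth function, and $|F|=\sqrt2|X_x|$. Hence $F\in H^1_\loc$. So $X_x$ and $X_y$ have nontangential limits a.e., and the trace is locally absolutely continuous with derivative $X_x$.

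Such a surface is \emph{stationary on} a $\CC^1$ submanifold $S\subset\R^n$ if
$$X(I)\subset S\quad\text{and}\quad X_y\perp T_XS\ \text{ a.e. on }I.$$
Submanifolds are embedded, have no boundary, and have dimension between $1$ and $n-1$. The surface is \emph{stationary in} a convex body $K$ (a compact convex set with interior points) if $X(I)\subset\partial K$ and $-X_y$ lies a.e. in the normal cone of $K$ at $X$, that is,
$$X_y\cdot(q-X)\ge0\quad\text{for all }q\in K.$$
Both notions are conformally invariant. A \emph{stationary disc} is a nonconstant map of $\overline\D$ which is stationary along all of $\mathbf T$. Finally, $X\in W^{1,2}(B^+,\R^n)$ is a \emph{minimizer} on a closed set $S$ if it has least energy among the maps which send almost all of $I$ into $S$ and have its values on the semicircle.

The systematic study of this problem begins with Courant \cite{Co}, who constructed minimizers on very general supports. Their traces may be unbounded. They are H\"older continuous if $S$ satisfies a chord-arc condition \cite[Section 2.5]{DHT}, and Lewy \cite{Le} and J\"ager \cite{Ja} proved higher regularity for analytic and for smooth supports.

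For solutions which do not minimize, comparison arguments are not available. Their boundary regularity is due to Gr\"uter, Hildebrandt and Nitsche \cite{GHN} and Dziuk \cite{Dz}. Another approach goes through the half-harmonic maps of Da Lio and Rivi\`ere \cite{DR}; see \cite{DP} for $\CC^2$ supports. All these estimates depend on the curvature of $S$. For wedges and polyhedral supports we refer to \cite{HSa,EL}.

If $S$ is a sphere, then discs of least area are constant. Struwe \cite{St} found a stationary disc on every $\CC^4$ sphere in $\R^3$, and Fraser \cite{Fr} treated smooth submanifolds of any codimension; see also \cite{LP,LSZ}. Gr\"uter and Jost \cite{GJ} obtained an embedded disc in every strictly convex $\CC^4$ body in $\R^3$. The recent multiplicity results \cite{HK,SSWZ} also concern smooth bodies. The nonsmooth cases known to us are tetrahedra (Smyth \cite{Sm}) and convex polyhedra in $\R^3$ (Jost \cite{Jo}).

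These works leave open whether regularity and existence of stationary solutions need the curvature of the support at all. For conformal maps of the plane they do not, by a theorem of Warschawski \cite{Wa}. We show that the same is true of minimal surfaces.

\begin{theorem}\label{reg}
{\rm a)} Let $X$ be stationary on a $\CC^1$ submanifold $S$. Then $F\in H^p_\loc$ for every $p<\infty$, and $X$ is locally H\"older continuous on $B^+\cup I$ with every exponent less than $1$. If $S\in\CC^{1,\gamma}$, $0<\gamma<1$, then $X\in\CC^{1,\gamma}_\loc(B^+\cup I)$.

{\rm b)} Let $S$ be the graph of a map $\varphi:\R^k\to\R^{n-k}$ with Lipschitz constant at most $\tan\theta$, where $0<\theta<\pi/2$, and assume that
\begin{equation}\label{range}
k\in\{1,n-1\}\quad\text{or}\quad\theta<\pi/4 .
\end{equation}
Let $X$ be a minimizer on $S$, or let $\varphi\in\CC^1$ and let $X$ be stationary on $S$. Then
\begin{align}
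|X(z)-X(w)|&\le C(\theta)E(X)^{1/2}|z-w|^{1-2\theta/\pi},&&z,w\in B^+_{1/4},\label{hol}\\
\|F\|_{L^p(I_{1/4})}&\le C(\theta,p)E(X)^{1/2},&&1\le p<\pi/(2\theta).\label{lp}
\end{align}
If $\varphi\in\CC^1$, then every minimal surface which is a minimizer is stationary.

{\rm c)} If a convex body $K$ lies between two concentric balls of radii $\rho_1\le\rho_2$, then every surface stationary in $K$ is locally H\"older continuous on $B^+\cup I$ with every exponent less than $\frac2\pi\arcsin(\rho_1/\rho_2)$.
\end{theorem}

For a convex body $K\subset\R^3$ put
$$w(K)=\inf_{|e|=1}\max_{t\in\R}\operatorname{area}\bigl(K\cap\{q:q\cdot e=t\}\bigr).$$

\begin{theorem}\label{ex}
Let $n\ge3$.

{\rm a)} Every compact $\CC^1$ submanifold of $\R^n$ supports a stationary disc.

{\rm b)} Every convex body in $\R^n$ contains a stationary disc.

{\rm c)} Every convex body $K\subset\R^3$ contains a stationary disc $X$ of area at most $w(K)$ such that $X|_\D$ is an embedding. Either $X(\D)$ lies in the interior of $K$, or $X(\overline\D)$ is a flat face of $K$, and the dihedral angle of $K$ equals $\pi/2$ at almost every point of the edge of this face.
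\end{theorem}

\begin{remark}
The usual weak formulation of stationarity uses vector fields tangent to $S$, and for $S\in\CC^1$ these are in general only continuous. For this reason finite boundary length is part of our definition. The estimates do not depend on that length. We do not prove existence for nonconvex Lipschitz supports, and we do not know whether the second alternative in Theorem~\ref{ex}~c) can always be avoided.
\end{remark}

\subsection{The organization of the paper}
The rest of this section contains two corollaries and examples of sharpness. Section 2 contains the two main lemmas. Lemma~\ref{apriori} is an a priori estimate. It reduces the boundary condition to a bound for the argument of one scalar holomorphic function, quadratic in $F$. Lemma~\ref{gain} supplies the integrability which that estimate requires. Theorem~\ref{reg} is proved in Section 3. In Section 4 we prove Theorem~\ref{ex} by approximating the support.

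\subsection{Some immediate consequences}

\begin{corollary}
Let $S\subset\R^3$ be a compact surface which is locally a Lipschitz graph. Then the trace of every minimizer on $S$ is locally rectifiable.
\end{corollary}

\begin{proof}
The minimizer is continuous by the chord-arc result quoted above. So a small half-disc is mapped into a cylinder in which $S$ is the graph of some $\varphi$ over a closed disc. Let $\Pi$ be the nearest point projection onto that disc. If $(Y_1,Y_2,Y_3)$ is a competitor on the graph of $\varphi\circ\Pi$, then $(\Pi(Y_1,Y_2),Y_3)$ is a competitor on $S$ with no more energy. Thus Theorem~\ref{reg}~b) applies to $\varphi\circ\Pi$.
\end{proof}

\begin{corollary}
If a convex body in $\R^3$ is strictly convex, or has $\CC^1$ boundary, then its interior contains a properly embedded stationary disc.
\end{corollary}

\begin{proof}
Such a body has no face of the kind described in Theorem~\ref{ex}~c).
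\end{proof}

\begin{remark}[Sharpness]
A conformal map onto a $\CC^1$ Jordan domain is stationary and need not be Lipschitz \cite[Chapter 3]{Po}. Next, $e^{i\theta}z^{1-2\theta/\pi}$ maps $\HH$ onto the region above the graph of $\tan\theta\,|x_1|$. It is a minimizer, because all competitors have the same integral of the Jacobian. Taking products with a Euclidean space, we see that the exponents in \eqref{hol} and \eqref{lp} are optimal for all $k$ and $n$.

Finally, \eqref{hol} fails if $2\le k\le n-2$ and $\theta>\pi/4$. It suffices to consider $\R^4=\mathbf C^2$. Choose a smooth $g$ with $g(r)=r$ near $0$, $g(1)=1$, $g'(1)=-1$ and $|g'|\le\tan\theta$, and let $\varphi(\zeta)=g(|\zeta|)\zeta/|\zeta|$. For $\zeta\in\mathbf T$ the tangent plane of the graph is spanned by $(\zeta,-\zeta)$ and $(i\zeta,i\zeta)$. So $\zeta\mapsto(\zeta,\zeta)$ is a stationary disc. Its compositions with $(jz-i)/(jz+i)$, $j\ge1$, have bounded energy and are not equicontinuous at $0$.
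\end{remark}

\section{Auxiliary results}

We use the elementary theory of Hardy spaces \cite{Du}, carried over to half-discs by conformal mapping. In particular, a function in $H^p_\loc$ converges to its boundary values in $L^p_\loc(I)$ as $y\to0$. A function in $H^1_\loc$ with real boundary values extends across $I$ by reflection. We also need Carleman's inequality \cite{Ca}, which after removal of a Blaschke factor reads
\begin{equation}\label{carl}
\frac1\pi\int_\D|g|^{2p}\le\Bigl(\frac1{2\pi}\int_{\mathbf T}|g|^p\Bigr)^2,\qquad g\in H^p(\D),\ p>0.
\end{equation}
The first lemma is the local form of a theorem of Helson--Sarason \cite{HS} and Neuwirth--Newman \cite{NN}.

\begin{lemma}\label{half}
If $R\in H^{1/2}_\loc$ and $R\ge0$ a.e. on $I$, then $R$ extends holomorphically to $B$ by reflection.
\end{lemma}

\begin{proof}
Let $R\not\equiv0$. In a small half-disc write $R=bg^2$, where $b$ is inner and $g\in H^1$. On the diameter $bg^2=|g|^2$, so $bg=\bar g$. Thus $g+bg$ and $i(g-bg)$ are $H^1$ functions which are real there. They extend, and so does $R=g\cdot bg$.
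\end{proof}

Fix $\theta\in(0,\pi/2)$, and put $L=\tan\theta$ and $\beta=2\theta/\pi$. Let $\mathcal W_\theta$ be the class of zero-free holomorphic functions $W$ on $\HH$ with $|\arg W|\le\theta$ and $|W(i)|=1$. It is compact under locally uniform convergence. Every measurable function $I\to[-\theta,\theta]$ is the boundary argument of some $W\in\mathcal W_\theta$, as one sees from its Poisson integral. We have $\Re W^{\pm1/\beta}\ge0$, and $|W|^{\pm p}\le\Re W^{\pm p}/\cos p\theta$ for $0<p<1/\beta$. For these $p$ it follows that $W^{\pm1}\in H^p_\loc$ and
\begin{equation}\label{W}
|W|^{\pm1}\le Cy^{-\beta}\ \text{ in }B^+,\qquad \sup_{0<y<1}\int_I|W(x+iy)|^p\,dx\le C(\theta,p).
\end{equation}
We write $v=(v^T,v^N)$ for the splitting of a vector into its first $k$ and last $n-k$ coordinates.

\begin{lemma}\label{apriori}
Let $F:B^+\to\mathbf C^n$ be holomorphic with $\int_{B^+}|F|^2\le1$. Assume one of the following, where $a-ib$ denotes the boundary value of $F$.
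\begin{itemize}
\item[(i)] Condition \eqref{range} holds, $F\in H^p_\loc$ for some $p>1/(1-\beta)$, and a.e. on $I$
$$a\cdot b=0,\qquad|a^N|\le L|a^T|,\qquad|b^T|\le L|b^N|.$$
\item[(ii)] $F\in H^1_\loc$, $F\cdot F=0$, and $b_n\ge|b|\cos\theta$ a.e. on $I$.
\end{itemize}
Then there is $W\in\mathcal W_\theta$ such that
\begin{equation}\label{dom}
|F|\le C(\theta)|W|\quad\text{in }B^+_{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
All constants depend only on $\theta$. We first construct a holomorphic function $Q$ with $|Q|\le C(1+|F|^2)$ in $B^+$ and
\begin{equation}\label{Q}
|\arg Q|\le2\theta,\qquad|F|^2\le C|Q|\qquad\text{a.e. on }I_{7/8}.
\end{equation}
Here $\arg0=0$.

Assume (i) with $\theta<\pi/4$. The boundary value of $G=(F^T,iF^N)$ is $\xi+i\eta$, where
\begin{equation}\label{xi}
\xi=(a^T,b^N),\qquad\eta=(-b^T,a^N).
\end{equation}
So $|\eta|\le L|\xi|$. Let $Q=G\cdot G$. On $I$ we have $Q=|\xi|^2-|\eta|^2+2i\xi\cdot\eta$. Hence $\Re Q\ge|F|^2\cos2\theta$ and $|\Im Q|\le\tan2\theta\,\Re Q$, which gives \eqref{Q}.

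Assume (i) with $\theta\ge\pi/4$ and $k=n-1$. Now $p>2$, so $F\cdot F\in H^1_\loc$. This function is real on $I$ and therefore extends to $B$, with $L^1(B)$ norm at most $2$. Thus $|a|^2-|b|^2\le M$ on $I_{7/8}$ for an absolute constant $M>0$. Since $|a_n|\le|a|\sin\theta$ and $|b|\cos\theta\le|b_n|$, we get
$$\frac{a_n^2}{\sin^2\theta}-\frac{b_n^2}{\cos^2\theta}\le M.$$
Write $iF_n=b_n+ia_n=\sqrt M\sinh(s+it)$ with $|t|\le\pi/2$. The inequality becomes
$$\cosh^2s\,\frac{\sin^2t}{\sin^2\theta}-\sinh^2s\,\frac{\cos^2t}{\cos^2\theta}\le1,$$
and this forces $|t|\le\theta$. Let $Q=M-F_n^2$. Its boundary value is $M\cosh^2(s+it)$. So $|\arg Q|\le2|t|\le2\theta$, and
$$|Q|=M(\sinh^2s+\cos^2t)\ge b_n^2+M\cos^2\theta\ge\tfrac12|F|^2\cos^2\theta .$$
The case $k=1$ reduces to this one on replacing $F$ by $iF$ and exchanging $T$ and $N$.

Assume (ii). The vectors $a$ and $b$ are orthogonal and have equal length, so $a_n^2+b_n^2\le|b|^2\le b_n^2/\cos^2\theta$. As $b_n\ge0$, this gives $|\arg(iF_n)|\le\theta$. Then \eqref{Q} holds for $Q=(iF_n)^2$.

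In each case choose $W\in\mathcal W_\theta$ with $\arg W=\frac12\arg Q$ a.e. on $I_{7/8}$. Then $R=Q/W^2$ is nonnegative there. In case (i) we have $1/p+\beta<1$, so $R\in H^{1/2}_\loc$ by H\"older's inequality. In case (ii) the function $iF_n/W$, whose square is $R$, is nonnegative on $I_{7/8}$ and belongs to $H^{1/2}_\loc$. In both cases Lemma~\ref{half} extends $R$ to $B_{7/8}$. By \eqref{W},
\begin{equation}\label{small}
\int_{B^+}\Bigl(\frac{1+|F|}{|W|}\Bigr)^{1/2}\le C\Bigl(\int_{B^+}(1+|F|)^2\Bigr)^{1/4}\Bigl(\int_{B^+}y^{-2/3}\Bigr)^{3/4}\le C.
\end{equation}
Hence $\int_{B_{7/8}}|R|^{1/4}\le C$, and $|R|\le C$ on $I_{3/4}$ by subharmonicity. Now \eqref{Q} gives $|F/W|\le C_1$ a.e. on $I_{3/4}$.

The function $v=(|F/W|^{1/2}-C_1^{1/2})_+$ is subharmonic in $B^+$. Since $F/W\in H^{1/2}_\loc$, it tends to $0$ in $L^1_\loc(I_{3/4})$ as $y\to0$. Its mollifications in $x$ therefore vanish continuously on the axis, and they remain subharmonic when extended by zero. We apply the mean value inequality to them on discs of radius $1/8$ and use \eqref{small}. This gives $v\le C$ in $B^+_{1/2}$.
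\end{proof}

\begin{remark}\label{comp}
By \eqref{W}, inequality \eqref{dom} bounds $F$ in $L^p(I_{1/4}+iy)$ for $0\le y\le1/4$ and $p<1/\beta$. It also gives $|F|\le Cy^{-\beta}$, so the primitives of $F$ are $(1-\beta)$-H\"older continuous in $B^+_{1/4}$ by the Hardy--Littlewood argument. Thus \eqref{dom} implies \eqref{hol} and \eqref{lp}.

A sequence $F_j$ satisfying \eqref{dom}, with varying $W_j$, has a subsequence converging to some $F$ which satisfies \eqref{dom}. Normalized primitives converge uniformly on $\overline{B^+_{1/4}}$. Hence the boundary values converge weakly in $L^p(I_{1/4})$ for $1<p<1/\beta$.
\end{remark}

To use case (i) we must get beyond $H^1$. For $\tau>0$ let
$$\Phi(t)=t\min(t,\tau)^{1/2},\qquad\text{so that}\qquad\Phi(\lambda t)\le\max(\lambda,\lambda^{3/2})\Phi(t).$$
Let $\mathcal M$ be the Hardy--Littlewood maximal operator on $\R$, and let $u^*$ be the nontangential maximal function of $u$.

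\begin{proposition}\label{BG}
With a constant independent of $\tau$,
$$\int_\R\Phi(v^*)\le C\int_\R\Phi(u^*),\qquad\int_\R\Phi\bigl((\mathcal Mg)^2\bigr)\le C\int_\R\Phi(g^2),$$
whenever $u+iv$ is holomorphic in $\HH$ and tends to $0$ at infinity, and $g\ge0$.
\end{proposition}

The first inequality follows from the theorem of Burkholder and Gundy \cite{BG}. That theorem compares the $\Phi$-integrals of $u^*$ and of the area integral of $u$, with constants depending on $\Phi$ only through its doubling constant; and $u$, $v$ have the same area integral. The second follows by integrating $|\{\mathcal Mg>\lambda\}|\le C\lambda^{-1}\int_{g>\lambda/2}g$ against $d\Phi(\lambda^2)$.

In the next proof the normal component controls the whole gradient, while flatness allows its contribution to be absorbed. Kalaj \cite{Ka} used this technique for H\"older norms of harmonic quasiconformal mappings. Here the control holds only on the boundary, and we measure differences by Calder\'on's maximal function, as in the theory of Hardy--Sobolev spaces \cite{KS}.

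\begin{lemma}\label{gain}
There is $\varepsilon=\varepsilon(n)\in(0,1)$ with the following property. Let $X$ be a minimal surface with $F\in H^1_\loc$. Suppose that $|X_y^T|\le|X_y^N|$ a.e. on $I$, and that
$$|X^N(s)-X^N(t)|\le\varepsilon|X(s)-X(t)|,\qquad s,t\in I.$$
Then $F\in H^{3/2}_\loc$.
\end{lemma}

\begin{proof}
Fix $\chi\in\CC_c^\infty(I)$ with $0\le\chi\le1$. Below, $C$ depends only on $n$, while $A$ may depend on $X$ and $\chi$ but not on $\tau$. Let $f=\chi X|_I$, let $Y$ be its Poisson integral in $\HH$, and put
$$G(z)=Y_x-iY_y=\frac1{\pi i}\int_\R\frac{f'(t)}{t-z}\,dt .$$
Choose $\chi_1\in\CC_c^\infty(I)$ equal to $1$ near $\operatorname{supp}\chi$, and define $G_1$ in the same way from $\chi_1X$. By reflection, $F-G_1$ is bounded near $\operatorname{supp}\chi$. Moreover
$$G(z)-\chi(x)G_1(z)=\frac1{\pi i}\int\frac{\chi(t)-\chi(x)}{t-z}(\chi_1X)'(t)\,dt+\frac1{\pi i}\int\frac{\chi'(t)X(t)}{t-z}\,dt .$$
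The first term is bounded, and the second is in $H^2(\HH)$. Also $G=O(|z|^{-2})$ at infinity. Therefore $G\in H^1(\HH)$, and $e=G-\chi F$ belongs to $L^1(\R)\cap L^2(\R)$. Since $|F|=\sqrt2|X_y|\le2|X_y^N|$ on $I$,
\begin{equation}\label{g1}
|G|\le2|Y_y^N|+3|e|\quad\text{a.e. on }\R.
\end{equation}

Taking the supremum over intervals $J$, define
$$f^\#(x)=\sup_{J\ni x}\frac1{|J|^3}\int_J\int_J|f(s)-f(t)|\,ds\,dt .$$
The $x$-derivative of the Poisson kernel has mean zero and is bounded by $Cy(y+|x-t|)^{-3}$. If $J$ is centred at $x$ and has length $y$, then the mean of $|f-f_J|$ over $2^jJ$ is at most $C2^jyf^\#(x)$, where $f_J$ is the mean of $f$ over $J$. We apply this to $f^N$ and sum over $j$, which gives $(Y^N_x)^*\le C(f^N)^\#$. The hypothesis implies
$$|f^N(s)-f^N(t)|\le\varepsilon|f(s)-f(t)|+A|\chi(s)-\chi(t)|,\qquad s,t\in\R .$$
Consequently
\begin{equation}\label{g2}
(Y_x^N)^*\le C\varepsilon f^\#+A(1+x^2)^{-1}.
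\end{equation}

Let $\widehat J=J\times(0,|J|)$. Join $s,t\in J$ by two vertical segments and a horizontal one, and average over the height. This yields
$$\frac1{|J|^3}\int_J\int_J|f(s)-f(t)|\,ds\,dt\le\frac3{|J|^2}\int_{\widehat J}|G|.$$
Transfer \eqref{carl}, with $p=1/2$, to $\HH$ by a M\"obius map sending $0$ to the centre of $\widehat J$. The right side is then at most $C$ times the square of the Poisson integral of $|G|^{1/2}$ at that centre. Hence
\begin{equation}\label{g3}
f^\#\le C\bigl(\mathcal M|G|^{1/2}\bigr)^2 .
\end{equation}

From \eqref{g1}--\eqref{g3}, Proposition~\ref{BG} and $\Phi(t)\le t^{3/2}$ we obtain
$$\int_\R\Phi(|G|)\le C\int_\R\Phi\bigl((Y_x^N)^*\bigr)+A\le C\varepsilon\int_\R\Phi(|G|)+A .$$
The integral is finite, because $\Phi(t)\le\sqrt\tau\,t$. Choose $\varepsilon$ so that $C\varepsilon\le1/2$, absorb, and let $\tau\to\infty$. We get $G\in H^{3/2}(\HH)$. This proves the lemma, since $F-G$ is bounded near the interior points of $\{\chi=1\}$.
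\end{proof}

We end with the known existence results for smooth supports.

\begin{proposition}\label{smooth}
{\rm a)} Let $S\subset\R^n$ be a smooth compact submanifold, $q_0\in S$ and $m\ge0$. Let $\sigma:[0,1]^m\times\overline\D\to\R^n$ be a $\CC^1$ map with $\sigma(t,\mathbf T)\subset S$ for all $t$, and with $\sigma(t,\cdot)\equiv q_0$ for $t$ in the boundary of the cube. If $\sigma$ represents a nonzero element of $\pi_{m+2}(\R^n,S)$, then $S$ supports a smooth stationary disc of energy at most $\max_tE(\sigma(t,\cdot))$.

{\rm b)} Let $K\subset\R^3$ be a smooth convex body of positive curvature, and let $|e|=1$. Then $K$ contains a smooth embedded stationary disc of area at most $\max_t\operatorname{area}(K\cap\{q\cdot e=t\})$.
\end{proposition}

For a) see \cite{Ye} when $m=0$, and \cite{Fr}, \cite[Theorem 1.1]{LP}, \cite{LSZ} when $m\ge1$. These results are applied in a large flat torus, which contains no minimal spheres. Part b) is the min-max theorem of \cite{GJ}, in the form \cite[Theorem 2.2]{HK}, for the sweepout by parallel plane sections.

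\section{Proof of the regularity theorem (Theorem~\ref{reg})}

If $X$ is stationary on the graph of a $\CC^1$ map $\varphi$, then $a=X_x$ and $b=X_y$ satisfy
\begin{equation}\label{bc}
a^N=D\varphi(X^T)a^T,\qquad b^T=-D\varphi(X^T)^*b^N\qquad\text{a.e. on }I.
\end{equation}
If $\|D\varphi\|\le L$, these relations imply the pointwise conditions in Lemma~\ref{apriori}~(i).

\subsection{Stationary surfaces}
a) Fix a point of $I$ and a number $\theta<\pi/6$ with $\tan\theta\le\varepsilon(n)$. Near the image of this point, $S$ is a graph of slope at most $\tan\theta$ over a ball in its tangent plane. After translating and dilating the parameter, we may assume that the point is $0$ and that $X(I)$ lies in this graph. By \eqref{carl} we may also assume that $E(X)<\infty$. Lemma~\ref{gain} gives $F\in H^{3/2}_\loc$. As $3/2>1/(1-\beta)$, Lemma~\ref{apriori} applies. Since $\theta$ can be arbitrarily small, the first assertion follows.

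Now let $S\in\CC^{1,\gamma}$. By \eqref{bc}, the vectors \eqref{xi} satisfy $\eta=\mathcal A\xi$, where the matrix $\mathcal A$ vanishes at $0$ and is of class $\CC^\delta$ with $\delta=\gamma/2$. A further dilation makes $\|\mathcal A\|_{\CC^\delta(I)}$ as small as we wish. Take $\chi,\chi_1$ as in Lemma~\ref{gain}, with $\chi=1$ near $0$, and let $\mathcal H$ be the Hilbert transform. By reflection, $\xi+\mathcal H(\chi_1\eta)$ is smooth near $\operatorname{supp}\chi$. The commutator of $\mathcal H$ and $\chi$ has a smooth kernel, so
$$\chi\xi+\mathcal H(\chi_1\mathcal A\,\chi\xi)\in L^2(\R)\cap\CC^\delta(\R).$$
The operator $u\mapsto\mathcal H(\chi_1\mathcal Au)$ is a contraction both on $L^2$ and on $L^2\cap\CC^\delta$. Since $\chi\xi\in L^2$, we get $\chi\xi\in\CC^\delta$. Thus the trace is Lipschitz near $0$, and we can repeat the argument with $\delta=\gamma$. The boundary values of $F$ are then of class $\CC^\gamma$ near $0$, and hence so is $F$.

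b) For stationary $X$, part a) gives $F\in H^p_\loc$ for all $p$. The estimates follow from \eqref{bc}, Lemma~\ref{apriori}~(i) and Remark~\ref{comp}.

c) Let the balls be centred at $0$. If $\nu$ is an outer unit normal at $q\in\partial K$, then $\nu\cdot q\ge\rho_1$. For $q_0\in\partial K$ with $|q-q_0|<\rho_1$ this gives
\begin{equation}\label{cone}
\nu\cdot\frac{q_0}{|q_0|}\ge\frac{\rho_1-|q-q_0|}{\rho_2}.
\end{equation}
So Lemma~\ref{apriori}~(ii) applies near each point of $I$ for every $\theta>\arccos(\rho_1/\rho_2)$, with the $n$-th axis in the direction $-q_0$.

\subsection{Minimizers and an approximation argument}
It remains to prove b) for a minimizer $X$. Fix $r<1$ and let $X^r(z)=X(rz)$. Let $\varphi_j$ be mollifications of $\varphi$, with graphs $S_j$. They have slope at most $L$ and converge uniformly to $\varphi$. By dominated convergence in the Gagliardo seminorm,
$$(\varphi_j-\varphi)\bigl((X^r)^T\bigr)\to0\quad\text{in }W^{1/2,2}(I).$$
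Extending these functions and adding them to $(X^r)^N$, we find maps $Y_j\to X^r$ in $W^{1,2}(B^+)$ with $Y_j(I)\subset S_j$.

Let $X_j$ be a minimizer on $S_j$ which equals $Y_j$ on the semicircle. It is harmonic. It is smooth up to $I$ by the regularity theory for two-dimensional minimizers on smooth supports \cite{DS,GuJ}. So it satisfies \eqref{bc} with $\varphi_j$. Lemma~\ref{apriori}~(i), which does not require conformality, applies to $X_j$.

A subsequence converges weakly to a competitor $X_*$ for $X^r$, and $E(X_*)\le\lim E(Y_j)=E(X^r)$. The map which equals $X_*(z/r)$ in $B_r^+$ and $X$ elsewhere is thus a minimizer, and hence harmonic. It agrees with $X$ on an open set, so $X_*=X^r$. By Remark~\ref{comp}, the estimate \eqref{dom} passes to $X^r$, with the factor $E(X)^{1/2}$. We then let $r\to1$.

If $\varphi\in\CC^1$, then $D\varphi_j(X_j^T)$ converges uniformly on $I_{1/4}$, while the boundary values of $F_j$ converge weakly. So \eqref{bc} holds in the limit. The same argument works near every point of $I$, which proves the last assertion of b).\qed

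\section{Proof of the existence theorem (Theorem~\ref{ex})}

\subsection{A nonconstant limit}
In case a), smoothing the embedding of $S$ gives $\CC^1$ diffeomorphisms $\Psi_j$ of $\R^n$ which tend to the identity in $\CC^1$ and for which $S_j=\Psi_j(S)$ is smooth. A closed manifold of positive dimension is not contractible. So $\pi_{m+2}(\R^n,S)\cong\pi_{m+1}(S)$ is nonzero for some $m\ge0$. Fix a $\CC^1$ representative $\sigma$ of a nonzero class, and apply Proposition~\ref{smooth}~a) to $\Psi_j\circ\sigma$.

In cases b) and c), let $0$ be an interior point of $K$. Choose smooth convex bodies $K_j$ of positive curvature with $K\subset K_j\subset(1+1/j)K$, and put $S_j=\partial K_j$. All these bodies lie between two fixed balls about $0$, of radii $\rho_1$ and $\rho_2$. Their radial functions $h_j$ are uniformly Lipschitz. In case b) we use a fixed $\sigma$ for the unit sphere, composed with $q\mapsto h_j(q/|q|)|q|q$. In case c) we use Proposition~\ref{smooth}~b), which gives embedded discs of area at most $w(K)+o(1)$.

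In each case we have smooth stationary discs $X_j$ on $S_j$ with $E(X_j)\le\Lambda$. In the convex cases they lie in $K_j$ by the maximum principle, so they are stationary in $K_j$. We parametrize them on $\HH$.

There are $r_0>0$ and $\theta$, independent of $j$, with the following property. If a half-disc is centred at $x\in\R$ and its diameter is mapped to within distance $r_0$ of $X_j(x)$, then Lemma~\ref{apriori} applies in it, after rescaling and a rotation of $\R^n$. In case a) we use (i) with $\theta=\pi/8$, since the tangent planes of the $S_j$ are equicontinuous. In the convex cases we use (ii) and \eqref{cone}.

If the whole trace were within $r_0$ of $X_j(0)$, we could apply the lemma in $B_R^+$. This would give $|F_j(z)|\le C\Lambda^{1/2}R^{\beta-1}y^{-\beta}$ for all large $R$, and $X_j$ would be constant. So there are $s,t\in\R$ with $|X_j(s)-X_j(t)|=r_0$. Since $X_j$ has a limit at infinity, one such pair has least distance. After an affine change of parameter,
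$$|X_j(0)-X_j(1)|=r_0,\qquad|X_j(s)-X_j(t)|\le r_0\ \text{ for }|s-t|\le1 .$$

The lemma now applies in every half-disc of radius $1/2$ centred on $\R$. By Remark~\ref{comp}, a subsequence converges locally uniformly on $\overline\HH$ to a nonconstant minimal surface $X$ with $E(X)\le\liminf E(X_j)$. Its trace is locally rectifiable and lies in $S$ or in $\partial K$. The boundary values of $\partial_yX_j$ converge weakly. In case a) the tangent projections at $X_j$ converge locally uniformly. In the convex cases $\partial_yX_j\cdot(q-X_j)\ge0$ for all $q\in K$. Hence $X$ is stationary along $\R$.

\subsection{The point at infinity}
In the convex cases we return to $\D$ by the Cayley map. Green's formula gives
$$\rho_1\int_{\mathbf T}|\partial_rX_j|\le\int_{\mathbf T}X_j\cdot\partial_rX_j=E(X_j)\le\Lambda .$$
So the $F_j$ are bounded in $H^1(\D)$, and $F\in H^1(\D)$. Thus $X$ is continuous on $\overline\D$ and has rectifiable trace. This proves b).

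In case a) we first make the following observation. There is $\varepsilon_1>0$ such that, if $Y$ is stationary on $S$, continuous on $\overline{B^+}$, and $E(Y)\le\varepsilon_1$, then Lemma~\ref{apriori} applies to $Y$ in $B^+_{1/4}$. Indeed, let $\lambda$ be the largest number in $(0,1]$ such that
$$|Y(s)-Y(t)|\le r_0\quad\text{whenever }s\in I,\ |t-s|\le\lambda(1-|s|).$$
By Theorem~\ref{reg}~a) and the lemma, $|Y(s)-Y(t)|\le C\varepsilon_1^{1/2}$ for $|t-s|\le\lambda(1-|s|)/4$. If $\lambda<1/4$, then sixteen such steps reach every $t$ with $|t-s|\le2\lambda(1-|s|)$. This contradicts the choice of $\lambda$ once $16C\varepsilon_1^{1/2}\le r_0$. So $\lambda\ge1/4$.

Let $U(s+it)=X(e^{s+it})$ for $0\le t\le\pi$. Let $e_m$ be the energy of $U$ on $P_m=[m,m+1]\times[0,\pi]$, so that $e_m\to0$. For large $m$, the observation and interior estimates give
\begin{equation}\label{neck}
[U]_{\CC^{3/4}(P_m)}+\sup_{0\le t\le\pi}\Bigl(\int_m^{m+1}|\nabla U|^3ds\Bigr)^{1/3}\le C(e_{m-1}+e_m+e_{m+1})^{1/2}.
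\end{equation}
We claim that for some $m_0$
\begin{equation}\label{decay}
e_m\le\tfrac12\max_{|l-m|\le m_0}e_l\qquad\text{for all }m\ge m_0 .
\end{equation}
This follows from the usual blow-up argument on necks. If the claim fails, there are $m_j\ge j$ with $e_l<2e_{m_j}$ for $|l-m_j|\le j$. We may assume that $U(m_j)\to q\in S$. By \eqref{neck}, a subsequence of
$$e_{m_j}^{-1/2}\bigl(U(\cdot+m_j)-U(m_j)\bigr)$$
converges, uniformly and in $W^{1,2}$ on each $P_l$, to a minimal surface $V$. Its energy is $1$ on $P_0$ and at most $2$ on every $P_l$.

Since $S\in\CC^1$, the map $V$ sends both boundary lines into the linear space $T_qS$. By Remark~\ref{comp} it is stationary on this space. In the corresponding splitting, the function $(F^T,iF^N)$ associated with $V$ is real on both lines. Repeated reflection and the energy bound turn it into a bounded entire function, so $V$ is affine. The constant vector $V_t$ is normal to $T_qS$, while $\pi V_t=V(i\pi)-V(0)$ is tangent. Thus $V_t=0$, and $V$ is constant by conformality. This contradiction proves \eqref{decay}.

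By \eqref{decay}, the numbers $\mu_m=\sup_{l\ge m}e_l$ satisfy $\mu_{m+m_0}\le\mu_m/2$. Hence $\sum_{m\ge0} e_m^{1/2}<\infty$. Now \eqref{neck} shows that $X$ has a limit at infinity and that its trace has finite length. This proves a).

\subsection{Embeddedness}
In case c) the limit disc has area at most $w(K)$. Suppose first that $X(\D)$ lies in the interior of $K$. Then $X|_\D$ is proper as a map into the interior, and it is a locally smooth limit of embeddings.

Assume that $X$ has a branch point $z_0$. The projection of $X-X(z_0)$ onto the tangent plane has the form $c(z-z_0)^d+O(|z-z_0|^{d+1})$, with $c\ne0$ and $d\ge2$. For large $j$, the surface $X_j$ then contains a simple closed curve which projects onto a small circle as a $d$-fold covering. This is impossible, since the sheets of such a covering are ordered by height. So $X$ is an immersion.

Two local sheets through a common point are limits of disjoint sheets. They are therefore tangent, and they are ordered as graphs. By the maximum principle they coincide. It follows that $X(\D)$ is an embedded surface and that $X$ is a finite covering of it. The fundamental group of a noncompact surface is free, so it is trivial if it is finite. Hence $X|_\D$ is an embedding.

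Suppose now that $X(\D)$ meets $\partial K$. By the maximum principle we can choose coordinates in which $K\subset\{q_3\ge0\}$ and $X$ takes its values in $\Sigma=K\cap\{q_3=0\}$. Then $X$ is holomorphic or antiholomorphic. At almost every point of $\mathbf T$, the vector $\partial_rX$ is a nonzero horizontal outer normal of $K$. So $X(\mathbf T)$ lies in the edge $\partial\Sigma$. It follows that $X(\overline\D)=\Sigma$, $X(\mathbf T)=\partial\Sigma$ and
\begin{equation}\label{face}
\operatorname{area}\Sigma\le w(K).
\end{equation}
The trace is absolutely continuous. Hence, for almost every $q\in\partial\Sigma$, the horizontal outer unit normal $\nu(q)$ of $\Sigma$ is a normal of $K$. Therefore $K\subset\Sigma\times[0,\infty)$, and a Riemann map onto $\Sigma$ is an embedded stationary disc.

It remains to prove the assertion about angles. Suppose it fails. Then for some $c>0$ the vector $\nu(q)+(0,0,c)$ is an outer normal of $K$ at all points $q$ of a set $\Gamma\subset\partial\Sigma$ of positive length. Choosing the first coordinate suitably and shrinking $\Gamma$, we may assume that $\min_\Sigma q_1=0$ and that $q_1\ge3h>0$ on $\Gamma$.

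For small $\delta>0$, consider the sections of $K$ by the parallel planes $q_3=\delta(q_1-s)$, $s\in\R$. Their vertical projections lie in $\Sigma$. If $s\ge h$, the projection misses $\Sigma\cap\{q_1<h\}$. If $s<h$, it misses every point within distance $c\delta h$ of $\Gamma$: above such a point the plane has height greater than $\delta h$, and so lies beyond a supporting plane of $K$. This neighbourhood of $\Gamma$ occupies area at least $c'\delta$ in $\Sigma$, because $\Gamma$ has positive length and $\Sigma$ is convex. So for small $\delta$ every section has area at most
$$\sqrt{1+\delta^2}\,(\operatorname{area}\Sigma-c'\delta)<\operatorname{area}\Sigma .$$
This contradicts \eqref{face} and completes the proof.\qed

\end{document}
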